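# Weak soliton resolution for nonlinear Schrödinger equations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study solutions of the nonlinear Schrödinger equation on $\mathbb R^d$, $d\ge1$, that stay bounded in $H^1$. The nonlinearity is energy-subcritical and at least mass-critical. No symmetry, smallness or spatial decay is assumed. We prove that every such solution splits into a free wave and finitely many clusters, which move with distinct asymptotic velocities and spread sublinearly. This proves the weak soliton resolution conjecture of Hassell, Jia and Wu. We also resolve each cluster into boundedly many non-radiating bubbles and a remainder whose frequency tends to zero in the cluster's frame. This extends Tao's decomposition for $d\ge5$, in a weaker topology, to all dimensions. The main tool is an almost-convexity principle for the mass distribution.

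## 1. Introduction

Consider
$$i\partial_tu+\Delta u=F(u),\qquad F(z)=f(|z|^2)z,\qquad x\in\mathbb R^d,\ d\ge1. \tag{1.1}$$
Here $f$ is real, $F$ is $C^1$ in the real sense, and
$$|F'(z)|\le C\big(|z|^{p_1-1}+|z|^{p_2-1}\big),\qquad 1<p_1\le p_2<\infty,\qquad (d-2)p_2<d+2. \tag{1.2}$$
There is no sign condition. A *bounded solution* is a solution $u\in C([0,\infty);H^1)$ with $E=\sup_t\|u(t)\|_{H^1}<\infty$. Its conserved mass is $M=\|u(t)\|_2^2$.

Soffer and Wu [SW] ask whether general solutions converge to "a free wave and independently moving localized parts". For (1.1) without symmetry, the difficulty is that the location of the interaction is not known in advance. Lumps of mass might collide, split and exchange radiation forever.

### Previous results

- Soffer and Wu [SW] construct the free part for very general interactions when $d\ge3$. They describe the remainder when the interaction is localized near the origin or near prescribed lines. For (1.1), such localization comes from radial symmetry, as in Tao [T1] and Liu–Soffer [LS].
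- Tao [T2] treats nonradial bounded solutions for intercritical nonlinearities and $d\ge5$. Along a subsequence of any sequence of times tending to infinity, the solution is a free wave plus boundedly many translated profiles. He leaves open whether their centers move asymptotically linearly [T2, Remarks 1.29–1.30].
- Jia [J], using Tao's theorem, proves $H^1$ scattering outside finitely many thin cones for $d\ge5$ and the focusing power $p=1+4/(d-1)$.
- Hassell, Jia and Wu formulate the *weak soliton resolution conjecture* for a class of equations on $\mathbb R^3$ [HJW, Conjecture 1.6]. It asserts $L^2$ scattering outside arbitrarily thin cones around finitely many rays. They prove scattering under the assumption that the solution is small in $L^\infty$ outside such cones.
- For the pure mass-critical power, the finite-time blow-up counterpart is treated in the recent preprint [X1]. For finite-variance data, the pseudoconformal transformation relates it to that case of Theorem 1.

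### New results

Fix a smooth cutoff $0\le\Theta\le1$, equal to $1$ on $|x|\le1$ and to $0$ on $|x|\ge2$.

**Theorem 1 (weak soliton resolution).** *Assume (1.2) with $p_1\ge1+4/d$, and let $u$ be a bounded solution. There exist $u_+\in H^1$, an integer $J\ge0$, distinct velocities $v_1,\dots,v_J$, masses $m_j\ge m_*(d,F,E)>0$, and a radius $\rho(t)\to\infty$ with $\rho(t)=o(t)$, such that the following holds. With*
$$u_j(t,x)=\Theta\Big(\frac{x-v_jt}{\rho(t)}\Big)u(t,x),$$
*we have, for every $0\le s<1$,*
$$\Big\|u(t)-e^{it\Delta}u_+-\sum_{j=1}^Ju_j(t)\Big\|_{H^s}\to0,\qquad \|u_j(t)\|_2^2\to m_j,\qquad M=\|u_+\|_2^2+\sum_jm_j .$$

In particular, if $x(t)$ is continuous and $\liminf_{t\to\infty}\|u(t)\|_{L^2(B(x(t),1))}>0$, then $x(t)/t$ converges to one of the $v_j$.

**Theorem 2 (resolution of the clusters).** *Under the same assumptions, every sequence $t_n\to\infty$ has a subsequence along which, for every $0\le s<1$,*
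$$u(t_n)=e^{it_n\Delta}u_++\sum_{k=1}^NU_k(0,\cdot-x_{k,n})+\sum_{j=1}^Je^{iv_j\cdot x/2}h_{j,n}+o_{H^s}(1).$$
*Moreover:*

1. *$N\le M/m_*$, $|x_{k,n}-x_{k',n}|\to\infty$ for $k\ne k'$, and $x_{k,n}/t_n\to v_{j(k)}$ for some $j(k)$.*
2. *Each $U_k$ solves (1.1) on $\mathbb R\times\mathbb R^d$, is bounded in $H^1$, and has mass at least $m_*$. It radiates in neither time direction: for every $\gamma>0$,*
$$\int_{|x-v_{j(k)}t|>\gamma|t|}|U_k(t)|^2\,dx\to0\qquad(t\to\pm\infty).$$
3. *$h_{j,n}$ is bounded in $L^2$, is supported in $|x-v_jt_n|\le6\rho(t_n)$, and satisfies $\|\nabla h_{j,n}\|_2\to0$.*

The terms $h_{j,n}$ cannot be omitted in this generality; see §6.2.

The next theorem needs no lower bound on $p_1$ beyond (1.2). It covers long-range nonlinearities, and all $H^1$ solutions of mass-subcritical equations.

**Theorem 3 (asymptotic velocity).** *Assume (1.2). For every bounded solution, the measures $\mu_t=t^d|u(t,ty)|^2\,dy$ converge weakly, as $t\to\infty$, to a measure $\mu$ of mass $M$.*

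**Corollary 4.** *Theorems 1 and 2 hold for every $H^1$ solution of the equations in [HJW], so their conjecture is true. They also hold for the cubic–quintic nonlinearity $F(u)=-|u|^2u+|u|^4u$, for all data in $H^1(\mathbb R^2)$ and all data in $H^2(\mathbb R^3)$. In the last case, $m_*$ may depend on the solution.*

The three-dimensional cubic–quintic equation is energy-critical, and it is left open in [HJW] even at the conditional level.

We do not prove full soliton resolution. The $U_k$ are not shown to be solitary waves, no rate is given for $\rho(t)/t$, and the errors are measured in $H^s$ with $s<1$.

### Method

The virial identity makes $\int(x_1-a-vt)_+|u|^2\,dx$ convex in $t$, apart from pressure terms on the wall $x_1=a+vt$. We let the wall move slightly, to the position that maximizes a penalized functional. It then lies where the density is low, and the error gains a power of the time scale (§2). Next we prove Strichartz estimates in wedges of small mass (§3). Wedges based at the origin give Theorem 1. Wedges based at late times inside a cluster give Theorem 2.

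The first step is inspired by the convex observables of Graf [G] and Dereziński [D] in $N$-body scattering, and it uses sup-convolution [LL]. A slope-constrained projection, possibly related to our wall, is used to prove blow-up in [X2]. The observable $x-2tD$ is central in [SW]. One-directional conic cutoffs with a frequency splitting appear in [HJW]. The forward/backward argument in §5 follows an idea of Enss [En].

We use the standard local theory, uniqueness in $L^\infty_tH^1$, conservation laws and Strichartz estimates [C]. Constants may depend on $d,F,E$.

## 2. Almost convexity

This section assumes only (1.2). Write $x=(x_1,x')$, $D_1=-i\partial_1$ and $[g](a)=\int g(a,x')\,dx'$. By rotation, everything below applies to any direction. Set $r_i=p_i+1$ and
$$\Pi=2|u|^2f(|u|^2)-2\int_0^{|u|^2}f,\qquad\text{so that}\qquad|\Pi|\le C(|u|^{r_1}+|u|^{r_2}).$$
The mass and momentum to the right of $a$ are
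$$\mathcal M(t,a)=\int_{x_1>a}|u|^2dx,\qquad \mathcal P(t,a)=2\operatorname{Im}\int_{x_1>a}\bar u\,\partial_1u\,dx .$$
Both are bounded and continuous. The local conservation laws read, in distributions,
$$\partial_t\mathcal M=-\partial_a\mathcal P,\qquad \partial_t\mathcal P=[4|\partial_1u|^2+\Pi]-\partial_a^2[|u|^2].$$
Hence there is a Lipschitz $C^1$ function $\Psi(t,a)$, convex in $a$, with
$$\partial_t\Psi=\mathcal P,\qquad\partial_a\Psi=-\mathcal M,\qquad\Psi(0,0)=0 .$$
For every $v\in\mathbb R$,
$$(\partial_t+v\partial_a)^2\Psi=\big[|(2D_1-v)u|^2+\Pi\big]-\partial_a^2[|u|^2]. \tag{2.1}$$

Put $\mathcal A=2D_1-x_1/t$. For $\kappa\in C_c^\infty(\mathbb R)$ and $W>0$, the same laws give
$$\frac d{dt}\int\kappa(v)\,\mathcal P(t,vW)\,dv=\frac1W\int\kappa\Big(\frac{x_1}W\Big)(4|\partial_1u|^2+\Pi)\,dx+O_\kappa(W^{-3}), \tag{2.2}$$
$$\frac d{dt}\int\kappa(v)\,(\mathcal P-v\mathcal M)(t,vt)\,dv=\frac1t\int\kappa\Big(\frac{x_1}t\Big)(|\mathcal Au|^2+\Pi)\,dx+O_\kappa(t^{-3}). \tag{2.3}$$

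**Proposition 2.1.** *There are $c\in(0,1)$ and $C$ such that, for all $a_0,v\in\mathbb R$ and every time interval of length at most $T$, $T\ge1$, the function $g(t)=\Psi(t,a_0+vt)$ is within $CT^{1-c}$ of a convex function on that interval.*

**Proof.** Let $L\ge1$ and $\ell=\sqrt L$. Put $\phi(a)=\pi^{-1}\operatorname{sech}a$ and $\phi_\ell=\ell^{-1}\phi(\cdot/\ell)$. Convolving in $a$, define
$$\tilde\Psi=\phi_\ell*\Psi,\qquad \nu=\phi_\ell*[|u|^2]=\partial_a^2\tilde\Psi,\qquad B=\phi_\ell*[|\Pi|]+|\phi_\ell''|*[|u|^2].$$
The function $\tilde\Psi$ is $C^2$ with bounded second derivatives, and $|\tilde\Psi-\Psi|\le C\ell$. By (2.1),
$$(\partial_t+v\partial_a)^2\tilde\Psi\ge-B.$$

*Step 1: the error is small where the density is low.* We claim that, for some $\vartheta>0$ and all $t$,
$$\int_{\{a:\ \nu(t,a)\le1/L\}}B(t,a)\,da\le CL^{-\vartheta/2}. \tag{2.4}$$
Tile $\mathbb R^d$ by unit cubes $Q$. Since $r_i>2$ is Sobolev-subcritical, the Gagliardo–Nirenberg inequality and the $H^1$ bound give $\vartheta\in(0,\frac12]$ with
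$$\int_Q|\Pi|\le C\|u\|_{L^2(Q)}^{2\vartheta}\|u\|_{H^1(Q)}^2 .$$
Let $x_Q$ be the center of $Q$ and $w_Q(a)=\phi((a-x_{Q,1})/\ell)$. On $Q$, the function $\phi((a-x_1)/\ell)$ is comparable to $w_Q(a)$. So $\nu(t,a)\le1/L$ implies $w_Q(a)\|u\|_{L^2(Q)}^2\le C\ell/L$ for every $Q$. For such $a$,
$$\phi_\ell*[|\Pi|](a)\le\frac C\ell\Big(\frac\ell L\Big)^{\vartheta}\sum_Qw_Q(a)^{1-\vartheta}\|u\|_{H^1(Q)}^2 .$$
The right side has integral at most $C(\ell/L)^\vartheta$. The other term of $B$ has integral at most $C\ell^{-2}$. This proves (2.4).

*Step 2: the adaptive wall.* Define
$$H(t,\lambda)=\max_{a\in\mathbb R}\Big(\tilde\Psi(t,a)-\frac{(a-\lambda)^2}{2L}\Big),$$
and let $a(t,\lambda)$ be the largest maximizer. Since $|\partial_a\tilde\Psi|\le M$, we have $0\le H-\tilde\Psi\le LM^2/2$. At a maximizer,
$$\lambda=a-L\,\partial_a\tilde\Psi(t,a),\qquad \nu(t,a)\le1/L .$$

Let $\lambda<\lambda'$ have maximizers $a,a'$. Adding the two maximality inequalities gives $a\le a'$. Since $\partial_a\tilde\Psi$ is nondecreasing, it follows that $\lambda'-\lambda\le a'-a$. Thus $\lambda\mapsto a(t,\lambda)$ pushes Lebesgue measure forward to a measure dominated by Lebesgue measure on $\{\nu\le1/L\}$. By (2.4),
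$$\int_{\mathbb R}B(t,a(t,\lambda))\,d\lambda\le CL^{-\vartheta/2}. \tag{2.5}$$

*Step 3: averaging.* The function
$$h_\lambda(t)=H(t,\lambda+vt)=\max_b\Big(\tilde\Psi(t,b+vt)-\frac{(b-\lambda)^2}{2L}\Big)$$
is a supremum of functions with uniformly bounded second derivatives. It is therefore semiconvex, and the singular part of $h_\lambda''$ is nonnegative. At almost every $t$ it has a second-order expansion and is touched from below by a maximizing function. Hence, in distributions,
$$h_\lambda''(t)\ge-B\big(t,a(t,\lambda+vt)\big).$$
Set $h=L^{-1}\int_{a_0}^{a_0+L}h_\lambda\,d\lambda$. Then $|h-g|\le CL$, and (2.5) gives $h''\ge-CL^{-1-\vartheta/2}$. On the given interval, $g$ is thus within $C(L+T^2L^{-1-\vartheta/2})$ of a convex function. Take $L=T^{4/(4+\vartheta)}$. ∎

For fixed $t$, let $\mathcal Q(\tau)=(g(t+\tau)-g(t))/\tau$. If $1\le\tau\le\tau'\le2\tau$, the proposition gives $\mathcal Q(\tau)\le\mathcal Q(\tau')+C\tau^{-c}$. These errors are summable over dyadic scales. The same argument applies to the left of $t$, and also $\mathcal Q(-\tau)\le \mathcal Q(\tau)+C\tau^{-c}$. Therefore, for all $1\le\tau\le\tau'$,
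$$\mathcal Q(-\tau')-C\tau^{-c}\le \mathcal Q(\tau)\le \mathcal Q(\tau')+C\tau^{-c}, \tag{2.6}$$
where the first inequality requires $\tau'\le t$.

**Proof of Theorem 3.** Apply the second inequality in (2.6) with base time $0$ and $a_0=0$. The bounded function $\Psi(t,vt)/t$ is almost increasing in $t$, so it converges for each $v$. Its second derivative in $v$ is the $y_1$-marginal of $\mu_t$. Hence the marginals of $\mu_t$ converge in distributions, in every direction.

Local mass conservation gives $|\frac d{dt}\int\Theta(x/\Lambda)|u|^2|\le C/\Lambda$. So for $t\ge1$,
$$\mu_t(|y|>2K)\le\int_{|x|>K}|u(0)|^2dx+C/K. \tag{2.7}$$
The family $\mu_t$ is therefore tight. Any two limit points have the same one-dimensional marginals, and hence the same Fourier transform. ∎

## 3. Strichartz estimates in wedges of small mass

From now on $p_1\ge1+4/d$. Define $q_i$ by $2/q_i=d(1/2-1/r_i)$. Then $2<q_i\le r_i$. Put $q=\max q_i$ and $\sigma=\min q_i-2>0$, and let
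$$S=L^\infty_tL^2_x\cap L^{q_1}_tL^{r_1}_x\cap L^{q_2}_tL^{r_2}_x,\qquad S'=L^{q_1'}_tL^{r_1'}_x+L^{q_2'}_tL^{r_2'}_x .$$
The norm of $S$ is the maximum of the three norms. For a spacetime set $\Omega$, write $\|u\|_{S(\Omega)}=\|1_\Omega u\|_S$, and similarly for $S'$.

Hölder's inequality gives
$$\||u|^{p_i}\|_{L^{q_i'}L^{r_i'}}\le\|u\|_{L^\infty L^{r_i}}^{r_i-q_i}\|u\|_{L^{q_i}L^{r_i}}^{q_i-1}.$$
Consequently,
$$\|F(u)\|_{S'(\Omega)}\le\Gamma\|u\|_{S(\Omega)}^{1+\sigma}\quad\text{if }\|u\|_{S(\Omega)}\le1,\qquad\iint_\Omega|\Pi|\le C\sum_i\|u\|_{S(\Omega)}^{q_i}. \tag{3.1}$$
The constant $\Gamma$ depends only on $F$ and on bounds for $\|u\|_{L^\infty L^{r_i}}$. The same $\Gamma$ therefore works for Galilean boosts and weak limits of $u$.

Fix $\alpha\in\mathbb R$, $\beta\in(\alpha,\infty]$, $\eta\in(0,1]$ and $W\in[1,\infty]$. For an interval $I\subset[1,\infty)$ and $0\le\lambda\le1$, set
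$$\Omega_\lambda(I)=\{(t,x):t\in I,\ \ \alpha-\lambda\eta<x_1/t<\beta+\lambda\eta,\ \ x_1<(3+\lambda)W\},$$
$$\Sigma_t=\{x:\ 0<\operatorname{dist}(x_1/t,[\alpha,\beta])<\eta\}.$$

**Proposition 3.1.** *There is $m_*=m_*(d,p_1,p_2,\Gamma)\in(0,1)$ with the following property. Let $u$ solve (1.1) on $I$ with $\|u\|_{L^\infty H^1}\le E$. Suppose that its mass in each time slice of $\Omega_1(I)$ is at most $\varepsilon$, where $0<\varepsilon\le m_*$. Define*
$$\omega(I')=\int_{I'}\Big(\frac{\|\mathcal Au\|_{L^2(\Sigma_t)}^2}{\varepsilon t}+\frac{\varepsilon^{-q}}{t^2}+\frac1{\varepsilon W}\Big)dt .$$

*(a) $\|u\|_{S(\Omega_0(I))}\le C_\eta\sqrt\varepsilon\,(1+\omega(I))$.*

*(b) If $|I|\le W$, then $\displaystyle\iint_{\Omega_0(I)}|\Pi|\,\frac{dx\,dt}t\le\frac{C_{\varepsilon,\alpha,\beta,\eta}}{\inf I}$.*

*(c) If $I=[R,\infty)$, $W=\infty$ and $\omega(I)<\infty$, then $\|u(t)-e^{it\Delta}g\|_{L^2(\alpha<x_1/t<\beta)}\to0$ for some $g\in L^2$.*

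**Proof.** *Step 1: a smoothing estimate.* Let $A\subset\mathbb R$ have measure at most $2\delta$. Let $b$ be a function with $|b|\le1$ that vanishes on the $\delta$-neighborhood of $A$. Then
$$\int_0^\infty\|1_A(x_1/t)\,b(2D_1)e^{it\Delta}g\|_2^2\frac{dt}t=\int_A\int_0^\infty\|(b(2D_1)e^{it\Delta}g)(vt,\cdot)\|_{L^2_{x'}}^2dt\,dv\le C\|g\|_2^2 .$$
To see this, use Plancherel in $(t,x')$ and the substitution $\xi_1\mapsto v\xi_1-\xi_1^2$ on each side of $v/2$. Its Jacobian is at least $\delta$ where $b(2\xi_1)\ne0$. This is the usual one-dimensional smoothing argument [KPV].

Combine the dual estimate with the Strichartz estimates. Since $q_i>2$, the Christ–Kiselev lemma [CK] allows us to restrict to earlier times. For $h$ supported in $\{x_1/t\in A\}$ we obtain
$$\Big\|\int_{t_0}^te^{i(t-s)\Delta}b(2D_1)h(s)\,ds\Big\|_S\le C\Big(\int t\|h(t)\|_2^2\,dt\Big)^{1/2}. \tag{3.2}$$

*Step 2: two cutoffs.* Let $0\le\lambda<\lambda'\le1$ and $\delta=(\lambda'-\lambda)\eta/6$. Choose smooth functions $\chi_1,\zeta,\chi_2:\mathbb R\to[0,1]$ that decrease from $1$ to $0$ as $\operatorname{dist}(\cdot,[\alpha,\beta])-\lambda\eta$ runs through
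$$[\delta,2\delta],\qquad[3\delta,4\delta],\qquad[5\delta,6\delta],$$
respectively. Their $k$-th derivatives are $O(\delta^{-k})$. Let $\theta(x_1)$ decrease from $1$ to $0$ on $[(3+\lambda)W,(3+\lambda')W]$, with $k$-th derivatives $O((\delta W)^{-k})$. If $W=\infty$, take $\theta=1$.

Write $\chi_i=\chi_i(x_1/t)$ and $Z=\zeta(2D_1)$, and define
$$w=(1-Z)\chi_1\theta u+Z\chi_2\theta u=\chi_1\theta u+Z(\chi_2-\chi_1)\theta u .$$
The symbol of $Z$ has total variation at most $2$. So $Z$ is bounded on $L^r$, $1<r<\infty$, uniformly in all parameters.

Away from the origin, the kernel of $Z$ is $O(\delta^{-1}x_1^{-2})$. On $\Omega_\lambda$ we have $\chi_1\theta=1$, and the support of $\chi_2-\chi_1$ is at distance at least $\delta t$. Hence, on each time slice of $\Omega_\lambda$,
$$\|w(t)-u(t)\|_{L^r}\le C\delta^{-2}t^{-1},\qquad r\in\{2,r_1,r_2\}. \tag{3.3}$$

A direct computation gives
$$(i\partial_t+\Delta)(\chi_i\theta u)=\chi_i\theta F(u)+\frac it\chi_i'\theta\,\mathcal Au+e_i,\qquad\|e_i(t)\|_2\le C\delta^{-2}(t^{-2}+W^{-1}). \tag{3.4}$$
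The symbol $1-\zeta$ vanishes within distance $\delta$ of $\operatorname{supp}\chi_1'$, and $\zeta$ vanishes within distance $\delta$ of $\operatorname{supp}\chi_2'$. So (3.2) applies to both terms containing $\mathcal Au$ in the equation for $w$.

Let $I'\subset I$ be compact with $\omega(I')\le1$, and apply Duhamel's formula to $w$ on $I'$. The initial value has norm at most $2\sqrt\varepsilon$. The terms with $\mathcal Au$ contribute $C\delta^{-1}(\varepsilon\omega(I'))^{1/2}$. The terms $e_i$ contribute $C\delta^{-2}\varepsilon\omega(I')$. The error (3.3) contributes at most $C\delta^{-2}\varepsilon\,\omega(I')^{1/q}$ in $L^{q_i}L^{r_i}$. The $L^\infty L^2$ norm of $u$ is controlled by hypothesis. Altogether,
$$\|u\|_{S(\Omega_\lambda(I'))}\le C_0\sqrt\varepsilon+C_0\|F(u)\|_{S'(\Omega_{\lambda'}(I'))}+\frac{C_1\sqrt\varepsilon}{(\lambda'-\lambda)^2}\,\omega(I')^{1/q}. \tag{3.5}$$
Here $C_0$ depends only on $d,p_1,p_2$, while $C_1$ may also depend on $E$ and $\eta$.

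*Step 3: induction on scales.* We compensate for the larger region on the right of (3.5) by subdividing time. Fix an integer $n\ge4^q$ and $c_1\in(0,1]$ with $4C_1c_1^{1/q}\le1$. For a compact interval $I_0\subset I$, put
$$A_k=\sup\big\{\|u\|_{S(\Omega_{1-2^{-k}}(I'))}:\ I'\subset I_0\text{ an interval},\ \omega(I')\le c_1n^{-k}\big\}.$$
An interval admissible for $A_k$ splits into $n$ intervals admissible for $A_{k+1}$. If $A_{k+1}\le1$, then (3.1) and (3.5) give
$$A_k\le(C_0+1)\sqrt\varepsilon+C_0n\Gamma A_{k+1}^{1+\sigma}.$$
For large $k$ the admissible intervals are uniformly short, so $A_k\le\sqrt\varepsilon$ by Sobolev embedding. Choose $m_*$ so small that
$$(C_0+2)\sqrt{m_*}\le1,\qquad C_0n\Gamma(C_0+2)^{1+\sigma}m_*^{\sigma/2}\le1 .$$
Downward induction gives $A_k\le(C_0+2)\sqrt\varepsilon$ for all $k\ge0$, uniformly in $I_0$.

*Step 4: conclusions.* For (a), divide $I$ into at most $1+\omega(I)/c_1$ intervals and use the bound on $A_0$.

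For (b), note that $\|\mathcal Au\|_{L^2(\Sigma_t)}$ is bounded, so $\omega(I\cap[T,2T])$ is bounded uniformly in $T$. By (a) and (3.1), the integral of $|\Pi|$ over $\Omega_0(I\cap[T,2T])$ is bounded. Sum over dyadic $T$.

For (c), the bound on $A_1$ gives $F(u)\in S'(\Omega_{1/2}(I))$. Form $w$ with $\lambda=0$ and $\lambda'=\frac12$. By (3.2), (3.4) and the dual Strichartz estimates, $e^{-it\Delta}w(t)$ is Cauchy in $L^2$. Now use (3.3). ∎

## 4. Proof of Theorem 1

Let $\mu$ be the measure from Theorem 3, and let
$$\mathcal V=\{v:\mu(\{v\})\ge m_*\}=\{v_1,\dots,v_J\},\qquad m_j=\mu(\{v_j\}).$$

Fix $y^0\notin\mathcal V$. Some hyperplane through $y^0$ has measure $\mu(\{y^0\})<m_*$. For $d\ge2$, almost every such hyperplane does, by Fubini's theorem. For $d=1$ this is trivial. Rotate so that the hyperplane is $\{y_1=v\}$, and choose $\eta\le1$ with $\mu(|y_1-v|\le4\eta)<m_*$. By Theorem 3, there is $R\ge1$ such that
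$$\int_{|x_1/t-v|\le4\eta}|u(t)|^2dx\le m_*\qquad(t\ge R).$$

Apply Proposition 3.1(b) with $[\alpha,\beta]=[v-3\eta,v+3\eta]$ and $W=\infty$. It shows that $|\Pi|/t$ is integrable on this wedge. Use (2.3) with $\kappa\ge0$ supported in $(v-3\eta,v+3\eta)$ and equal to $1$ on $[v-2\eta,v+2\eta]$. The differentiated quantity is bounded, so
$$\int_R^\infty\int_{|x_1/t-v|\le2\eta}|\mathcal Au|^2\,\frac{dx\,dt}t<\infty .$$
Proposition 3.1(c), with $[\alpha,\beta]=[v-\eta,v+\eta]$, now shows that $u$ scatters in $|x_1/t-v|<\eta$.

To patch these statements together, use the unitary maps
$$\mathcal U_tg(y)=t^{d/2}e^{-it|y|^2/4}g(ty).$$
The formula for the free propagator gives $\mathcal U_te^{it\Delta}g\to\mathcal U_\infty g$ in $L^2$, where $\mathcal U_\infty g(y)=(2i)^{-d/2}\hat g(y/2)$ is also unitary.

We have shown that $\mathcal U_tu(t)$ converges in $L^2$ near every point outside $\mathcal V$. By (2.7), it converges in $L^2$ outside every neighborhood of $\mathcal V$. The limit belongs to $L^2(\mathbb R^d)$; write it as $\mathcal U_\infty u_+$. Then
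$$\mu=|\mathcal U_\infty u_+|^2dy+\sum_jm_j\delta_{v_j}, \tag{4.1}$$
which gives the mass identity. Also $\mathcal U_tu(t)\rightharpoonup\mathcal U_\infty u_+$, so $e^{-it\Delta}u(t)\rightharpoonup u_+$. Hence $u_+\in H^1$.

A diagonal argument gives $\rho(t)\to\infty$, with $\rho(t)=o(t)$, such that
$$\|u(t)-e^{it\Delta}u_+\|_{L^2(\operatorname{dist}(x,t\mathcal V)\ge\rho(t))}\to0 .$$
The free wave has vanishing mass in balls of radius $2\rho(t)$. This proves the decomposition in $L^2$. It also shows that
$$\int_{\rho(t)\le|x-v_jt|\le2\rho(t)}|u(t)|^2dx\to0, \tag{4.2}$$
and, with (4.1), that $\|u_j(t)\|_2^2\to m_j$. All terms are bounded in $H^1$, so interpolation gives convergence in $H^s$ for $s<1$. ∎

## 5. Proof of Theorem 2

We treat one cluster at a time. After a Galilean boost, its velocity is zero. Let $\mathsf p=\lim_{t\to\infty}\Psi(t,0)/t$.

### 5.1. The mass is at rest on all intermediate scales

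**Lemma 5.1.** *Let $t_n\to\infty$.*

*(a) If $0<\Lambda_n=o(t_n)$, there are $\gamma_n\to0$ such that, for $t,t'\in[t_n-\Lambda_n,t_n+\Lambda_n]$ and $-\Lambda_n\le a<a+b\le\Lambda_n$,*
$$\mathcal M(t',a+b)\le\mathcal M(t,a)+\frac2b\big(\gamma_n|t-t'|+C|t-t'|^{1-c}\big).$$

*(b) If $a_n=o(t_n)$, $s_n=o(t_n)$, $s_n\to\infty$ and $\kappa\in C_c^\infty(\mathbb R)$, then*
$$\int\kappa(v)\,\mathcal P(t_n,a_n+vs_n)\,dv\to\mathsf p\int\kappa .$$

**Proof.** Apply (2.6) to $g=\Psi(\cdot,a)$ with $\tau'=t$. Since $\Psi$ is Lipschitz, both $\mathcal Q(t)$ and $\mathcal Q(-t)$ tend to $\mathsf p$, uniformly for $|a|\le\Lambda_n$ and $|t-t_n|\le\Lambda_n$. Thus
$$|\Psi(t',a)-\Psi(t,a)-\mathsf p(t'-t)|\le\gamma_n|t'-t|+C|t'-t|^{1-c}. \tag{5.1}$$
For $|t'-t|\le1$ this follows directly from the Lipschitz bound. Part (a) follows from (5.1) at $a$ and $a+b$, together with
$$b\,\mathcal M(\cdot,a+b)\le\Psi(\cdot,a)-\Psi(\cdot,a+b)\le b\,\mathcal M(\cdot,a).$$

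For (b), put $g_n(t)=\int\kappa(v)\Psi(t,a_n+vs_n)\,dv$. By (2.2), $|g_n''|\le C/s_n$. For fixed $\gamma>0$, (5.1) gives
$$g_n'(t_n)=\frac{g_n(t_n+\gamma s_n)-g_n(t_n)}{\gamma s_n}+O(\gamma)=\mathsf p\int\kappa+o(1)+O(\gamma).$$
Let $\gamma\to0$. ∎

### 5.2. Slabs of small mass contain few moving waves

**Lemma 5.2.** *Let $\zeta\in C_c^\infty(\{\xi_1>0\})$ with $0\le\zeta\le1$. There are $\varepsilon_\zeta,C_\zeta>0$ such that the following holds for $0<\varepsilon\le\varepsilon_\zeta$. Let $t_n\to\infty$ and $R_n\to\infty$, and let $a_n<b_n$ both be $o(t_n)$. If $\int_{a_n<x_1<b_n}|u(t_n)|^2\le\varepsilon$, then*
$$\limsup_{n\to\infty}\int_{a_n+R_n<x_1<b_n-R_n}|\zeta(D)u(t_n)|^2dx\le C_\zeta\,\varepsilon^{1+\sigma}.$$

The exponent is greater than $1$, so we will be able to sum over $O(1/\varepsilon)$ slabs.

**Proof.** We may assume $b_n-a_n>2R_n$. Write $b_n-a_n=5W_n$. Decreasing $R_n$ strengthens the claim, so we may also assume $R_n=o(W_n)$.

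It suffices to treat the left half of the slab. The right half follows by applying the same argument to $\bar u(2t_n-t,-x)$. This symmetry commutes with $\zeta(D)$. By conservation of mass and momentum, it preserves the conclusions of Lemma 5.1, with a different constant $\mathsf p$.

Drop the index $n$. Translate space and time so that $a_n$ becomes $0$ and $t_n$ becomes $R$. Choose $\eta\le\frac18$ and $K\ge1$ with $8\eta\le2\xi_1\le K$ on $\operatorname{supp}\zeta$. Assume $\varepsilon\le\min(m_*/2,1/(4K))$, and set
$$T=\varepsilon W,\qquad I=[R,T].$$
All limits below are as $n\to\infty$ with $\varepsilon$ fixed.

*Step 1: the mass stays small.* By Lemma 5.1(a), uniformly for $t\in I$,
$$\mathcal M(t,\eta t)\le\mathcal M(R,0)+o(1),\qquad\mathcal M(t,4W)\ge\mathcal M(R,5W)-o(1).$$
Since $\mathcal M(R,0)-\mathcal M(R,5W)\le\varepsilon$, we obtain
$$\operatorname{osc}\{\mathcal M(t,a):t\in I,\ \eta t\le a\le4W\}\le\varepsilon+o(1). \tag{5.2}$$
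In particular, the mass in $\eta t<x_1<4W$ is at most $2\varepsilon$ for large $n$. Proposition 3.1(b), with $\alpha=2\eta$ and $\beta=\infty$, gives
$$\int_I\int_{2\eta t<x_1<3W}|\Pi|\,\frac{dx\,dt}t\to0. \tag{5.3}$$

*Step 2: the nonlinearity is small.* Integrate (2.3) over $I$, with $0\le\kappa\le1$ supported in $(2\eta,5\eta)$ and equal to $1$ on $[3\eta,4\eta]$. The two endpoint terms involving $\mathcal P$ have the same limit, by Lemma 5.1(b). Those involving $\mathcal M$ differ by at most $\varepsilon+o(1)$, by (5.2). Using (5.3), we get
$$\int_I\int_{3\eta t<x_1<4\eta t}|\mathcal Au|^2\,\frac{dx\,dt}t\le\varepsilon+o(1).$$
Apply Proposition 3.1(a) with $\alpha=4\eta$, $\beta=\infty$ and mass bound $2\varepsilon$. We have $\omega(I)\le2$ for large $n$. On $\Omega=\{t\in I,\ 4\eta t<x_1<3W\}$ this gives $\|u\|_{S(\Omega)}\le C_\eta\sqrt\varepsilon$. If $\varepsilon_\zeta$ is small enough, (3.1) yields
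$$\|F(u)\|_{S'(\Omega)}\le C_\eta\,\varepsilon^{(1+\sigma)/2}. \tag{5.4}$$

*Step 3: a later time with vanishing kinetic energy.* Let $\mathcal R_t=\{6\eta t<x_1<2.9W\}$. Integrate (2.2) over $[T/2,T]$, now with $\kappa\ge0$ supported in $(2\eta\varepsilon,3)$ and equal to $1$ on $[3\eta\varepsilon,2.9]$. Lemma 5.1(b) and (5.3) give
$$\frac1W\int_{T/2}^T\int_{\mathcal R_t}|\partial_1u|^2dx\,dt\to0 .$$
Hence there are times $t_*\in[T/2,T]$ with
$$\|\partial_1u(t_*)\|_{L^2(\mathcal R_{t_*})}\to0. \tag{5.5}$$

*Step 4: duality.* Put
$$g=1_{\{R<x_1<2.5W\}}\,\zeta(D)u(R),\qquad z(t)=e^{i(t-R)\Delta}\zeta(D)g .$$
For $y\in\operatorname{supp}g$, $\xi\in\operatorname{supp}\zeta$ and $t\in I$,
$$8\eta t\le y_1+2(t-R)\xi_1\le2.75W .$$
So if $x\notin\mathcal R_t$, then $|x-y-2(t-R)\xi|\ge c_\zeta(t+|x-y|)$. Repeated integration by parts in the kernel of $e^{i(t-R)\Delta}\zeta(D)$ gives
$$\|z(t)\|_{L^r(\mathcal R_t^c)}+\|D_1^{-1}z(t)\|_{L^r(\mathcal R_t^c)}\le C_\zeta t^{-2},\qquad2\le r\le\infty. \tag{5.6}$$

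By Duhamel's formula,
$$\|g\|_2^2=\langle u(R),z(R)\rangle\le|\langle D_1u(t_*),D_1^{-1}z(t_*)\rangle|+\int_R^{t_*}|\langle F(u),z\rangle|\,dt .$$
The first term tends to zero by (5.5) and (5.6). In the second, the region outside $\mathcal R_t$ contributes $O(1/R)$, by (5.6) and the boundedness of $F(u)$ in $L^{r_1'}+L^{r_2'}$. Inside $\mathcal R_t$, use (5.4) and $\|z\|_S\le C\|g\|_2$. We conclude that
$$\|g\|_2^2\le C_\zeta\,\varepsilon^{(1+\sigma)/2}\|g\|_2+o(1),$$
which proves the lemma. ∎

### 5.3. The bubbles

Let $t_n\to\infty$, $\rho_n=\rho(t_n)$ and $w_n=\Theta(\cdot/\rho_n)u(t_n)$. We pass to subsequences freely.

Suppose $w_n(\cdot+x_n)\rightharpoonup\varphi\ne0$ in $H^1$. Then $|x_n|\le2\rho_n+O(1)$. By (4.2), $\Theta(x_n/\rho_n)\to1$, so also $u(t_n,\cdot+x_n)\rightharpoonup\varphi$.

The solutions $u(t_n+t,\cdot+x_n)$ are bounded in $H^1$, and their time derivatives are bounded in $H^{-1}$. By local compactness and uniqueness, they converge weakly in $H^1$ at each time to a solution $U\in C(\mathbb R;H^1)$. This solution is bounded in $H^1$ and has $U(0)=\varphi$.

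We show that $U$ does not radiate. The $x_1$-marginals of $|u(t_n,\cdot+x_n)|^2$ converge vaguely to a finite measure $\mu'$ on $\mathbb R$. Fix $0<\gamma<K$ and $t\ne0$. Apply Lemma 5.1(a) at both faces of the slab $\gamma|t|<x_1-x_{n,1}<K|t|$, with $b=\gamma|t|/2$. Letting $n\to\infty$ gives
$$\int_{\gamma|t|<x_1<K|t|}|U(t)|^2dx\le\mu'\big([\gamma|t|/2,\,2K|t|]\big)+C\gamma^{-1}|t|^{-c}.$$
The right side tends to zero as $t\to\pm\infty$. The same holds for every coordinate direction and its opposite. Together with (2.7) for $U$, in both time directions, this gives
$$\int_{|x|>\gamma|t|}|U(t)|^2dx\to0\qquad\text{for every }\gamma>0 .$$
The asymptotic velocity measure of $U$ is therefore $\|\varphi\|_2^2\delta_0$. Applying (4.1) to $U$ shows that $\|\varphi\|_2^2\ge m_*$.

Now extract nonzero weak limits of translates one at a time, as in the usual profile decomposition [Ge]. Their centers diverge from one another. Each extraction lowers the limiting mass of the remainder by at least $m_*$, so the process stops after at most $m_j/m_*$ steps. We obtain
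$$w_n=\sum_k\varphi_k(\cdot-x_{k,n})+h_n,$$
where $h_n$ is bounded in $H^1$ and $h_n(\cdot+y_n)\rightharpoonup0$ for every sequence $y_n$.

### 5.4. The remainder has zero frequency

Fix $\xi^0\ne0$. Choose a basis of unit vectors $e_1,\dots,e_d$ with $e_l\cdot\xi^0>0$ for all $l$. Choose $\zeta\in C_c^\infty$, with $0\le\zeta\le1$, equal to $1$ near $\xi^0$ and supported where all $e_l\cdot\xi>0$. We claim that
$$\|\zeta(D)h_n\|_2\to0. \tag{5.7}$$

Since all translates of $h_n$ tend weakly to zero, $\|\zeta(D)h_n\|_\infty\to0$. Choose $R_n\to\infty$ so slowly that $R_n^d\|\zeta(D)h_n\|_\infty^2\to0$.

Fix a small $\varepsilon>0$. For each $l$, divide $\{|x\cdot e_l|<3\rho_n\}$ into $\lceil M/\varepsilon\rceil$ parallel slabs, each carrying mass at most $\varepsilon$ at time $t_n$. Let $B_n$ be the union of the following sets:

- the balls $B(x_{k,n},R_n)$;
- the set of points that, for every $l$, lie within $R_n$ of a face of a slab in direction $e_l$.

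Since the $e_l$ form a basis, $|B_n|\le C_\varepsilon R_n^d$. Hence $\|\zeta(D)h_n\|_{L^2(B_n)}\to0$.

Outside $B_n$, the functions $\zeta(D)\varphi_k(\cdot-x_{k,n})$ tend to zero in $L^2$. Also,
$$\zeta(D)w_n=\Theta(\cdot/\rho_n)\,\zeta(D)u(t_n)+o_{L^2}(1).$$
Every point of $\{|x|\le2\rho_n\}\setminus B_n$ lies in one of the slabs, at distance greater than $R_n$ from its faces. Summing Lemma 5.2 over the slabs gives
$$\limsup_n\|\zeta(D)h_n\|_2^2\le d\,\lceil M/\varepsilon\rceil\,C_\zeta\,\varepsilon^{1+\sigma}.$$
Letting $\varepsilon\to0$ proves (5.7).

Cover compact frequency annuli by finitely many such cutoffs, and use the $H^1$ bound at high frequencies. It follows that $\|1_{|D|>\delta_n}h_n\|_2\to0$ for some $\delta_n\to0$. The mass of $h_n$ outside $|x|\le3\rho_n$ also tends to zero. Therefore
$$h_n'=\Theta\big(\cdot/(3\rho_n)\big)\,1_{|D|\le\delta_n}h_n$$
satisfies $\|\nabla h_n'\|_2\to0$ and $\|h_n-h_n'\|_{H^s}\to0$ for $s<1$.

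Finally, undo the boost, passing to a subsequence on which the constant phases of the bubbles converge. Repeat this for each cluster and insert the results into Theorem 1. This proves Theorem 2. ∎

## 6. Applications and an example

### 6.1. Proof of Corollary 4

The equations of [HJW] satisfy (1.2) with $d=3$, $p_1=3$ and $p_2<5$. The planar cubic–quintic equation satisfies it with $p_1=3$ and $p_2=5$. In both cases, conservation of mass and energy makes every $H^1$ solution global and bounded.

For the cubic–quintic equation on $\mathbb R^3$, we use [TVZ, Theorem 1.1]. Solutions with $H^1$ data are global, and on each unit time interval the Strichartz norms of $u$ and $\nabla u$ are bounded in terms of the $H^1$ norm. That norm is uniformly bounded by the conservation laws, and $H^2$ regularity persists.

It suffices to prove that $u(0)\in H^2$ implies $\sup_{t\ge0}\|u(t)\|_\infty<\infty$. Indeed, we can then modify $F$ outside the range of $u$ so that (1.2) holds with $p_1=p_2=3$.

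Suppose instead that there are $t_n\to\infty$ and $x_n$ with
$$\Lambda_n=|u(t_n,x_n)|=\sup_{0\le t\le t_n}\|u(t)\|_\infty\to\infty .$$
For $-\Lambda_n^4\le t\le0$, set
$$u_n(t,x)=\Lambda_n^{-1}u(t_n+\Lambda_n^{-4}t,\ x_n+\Lambda_n^{-2}x),\qquad F_n=|u_n|^4u_n-\Lambda_n^{-2}|u_n|^2u_n .$$
Then $|u_n|\le1=|u_n(0,0)|$. By scale invariance, the following norms are bounded on this interval:
$$\|u_n\|_{L^\infty\dot H^1\cap L^{10}_{t,x}},\qquad\|\nabla u_n\|_{L^{10}L^{30/13}},\qquad\|\nabla F_n\|_{L^2L^{6/5}} .$$

The free wave $e^{it\Delta}u(0)$ is bounded in $L^\infty$, and $F(u)$ is bounded in $L^1$. By the dispersive estimate, the part of Duhamel's formula coming from times before $t_n-1$ is bounded in $L^\infty$ on $[t_n-\frac12,t_n]$. Thus, for each fixed $t\le0$,
$$u_n(t)=G_n(t)+o_{L^\infty}(1),\qquad G_n(t)=-i\int_{-\Lambda_n^4}^te^{i(t-s)\Delta}F_n(s)\,ds .$$

A subsequence of $u_n$ converges in $C_{\rm loc}((-\infty,0];L^2_{\rm loc})$ to a function $U$ satisfying the same bounds. Weak convergence of $\nabla F_n$ in $L^2L^{6/5}$ gives
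$$\nabla U(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}\nabla(|U|^4U)\,ds .$$
By Hölder's inequality,
$$\|\nabla(|U|^4U)\|_{L^2L^{6/5}}\le C\|U\|_{L^{10}_{t,x}}^4\|\nabla U\|_{L^{10}L^{30/13}}.$$
Divide $(-\infty,0]$ into finitely many intervals on which $\|U\|_{L^{10}_{t,x}}$ is small. The Strichartz estimates show that $U=0$ on each of them in turn.

On the other hand, $|u_n|^4+\Lambda_n^{-2}|u_n|^2$ is bounded in $L^2\cap L^\infty$, so $\nabla F_n$ is bounded in $L^\infty_t(L^1\cap L^2)$. Use the $L^{4/3}\to L^4$ dispersive estimate for $|s|\le1$ and the $L^1\to L^\infty$ estimate for $|s|\ge1$. These show that $\nabla G_n(0)$ is bounded in $L^4+L^\infty$. By Morrey's inequality, the functions $G_n(0)$ are equicontinuous. Since $|G_n(0,0)|\to1$, we get $U(0)\ne0$, a contradiction. ∎

### 6.2. The zero-frequency term can be nonzero

Take $d=1$ and $F(u)=-|u|^4u$. Let $\psi$ be the solution with datum $(1+a)Q$, where $Q$ is the ground state and $a>0$ is small. By [MR], it blows up at a finite time $T$, with $\|\partial_x\psi(t)\|_2=o((T-t)^{-1})$. Its variance stays bounded by the virial identity.

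The pseudoconformal transform
$$u(t,x)=t^{-1/2}e^{ix^2/4t}\,\psi(T-1/t,\,x/t),\qquad t\ge1/T,$$
is then a solution that is bounded in $H^1$. Moreover,
$$\|u(t)\|_6^6\le Ct^{-2}\|\partial_x\psi(T-1/t)\|_2^2\to0,$$
so it has no bubbles. It does not scatter, because $\psi$ has no strong $L^2$ limit at time $T$ [MT]. Thus $J\ge1$, and the terms $h_{j,n}$ carry all the mass of the clusters.

In the intercritical setting of [T2], with $d\ge5$, these terms vanish. Our argument does not decide whether they can occur when $d\le4$ and $p_1>1+4/d$.
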